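\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathscr J}
\newcommand{\F}{\mathcal F}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\BB}{BB}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Baum--Bott indices and singularities in leaf closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the number of singularities in a leaf closure
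on an arbitrary compact complex surface. If the singularities are
nondegenerate and no compact curve is invariant, every leaf
accumulates at singular points whose Baum--Bott indices have a real
sum, at least equal to the self-intersection of the normal bundle.
There is no genericity, hyperbolicity or K\"ahler hypothesis. In the
plane the resulting count is quadratic in the degree when the
eigenvalue ratios are bounded, and the Jouanolou foliations attain it.
On every projective surface, every leaf of a generic foliation with
sufficiently ample normal bundle accumulates at all singularities.
We also obtain the sharp count for finite pullbacks of Jouanolou
foliations. In any dimension, each leaf closure of a codimension one
foliation with ample normal bundle contains an open piece of a
codimension two component of the singular set.
\end{abstract}

\maketitle

\section{Introduction}

We ask how many singular points must lie in the closure of a leaf of
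a holomorphic foliation on a compact complex surface. For \(\PP^2\),
Camacho, Lins Neto and Sad asked whether there is always one
\cite{CLS}. Lower bounds have been obtained for particular families.
Loray and Rebelo found open sets of foliations with all leaves dense
\cite{LR}. For the Jouanolou foliation \(\J_d\), induced by
\[
z_2^d\partial_{z_1}+z_3^d\partial_{z_2}+z_1^d\partial_{z_3},
\qquad d\geq2,
\]
Camacho and de Figueiredo found one singular point in every leaf
closure when \(d\leq5\) \cite{CF}. Corr\^ea and Reis found at least
\(b_d=\max\{1,3\lfloor(d+1)/2\rfloor-3\}\) in every degree
\cite[Theorem~3]{CR}, and carried this bound to perturbations and
finite pullbacks. Gehlawat, building on \cite{AD,G1}, then showed that
all \(d^2+d+1\) singular points occur \cite{G2}. His result covers an
open class of plane foliations, defined by a gradient-like real flow,
and the structurally stable component of \(\J_d\).

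Our bound depends only on the normal bundle \(N\) and on the
eigenvalues at the singular points. A singularity \(p\) is
\emph{nondegenerate} if both eigenvalues are nonzero, and
\emph{hyperbolic} if their ratio \(\lambda\) is moreover not real.
The Baum--Bott index of a nondegenerate singularity is
\(\BB(p)=\lambda+\lambda^{-1}+2\).

\begin{theorem}\label{thm:main}
Let \(\F\) be a holomorphic foliation with nondegenerate singularities
on a compact complex surface. Let \(L\) be a regular leaf whose closure
contains no invariant compact curve. There is a set
\(P\subset\overline L\cap\Sing(\F)\) such that
\[
\sum_{p\in P}\BB(p)\in\mathbb R
\qquad\text{and}\qquad
\sum_{p\in P}\BB(p)\geq N^2 .
\]
In particular:
\begin{enumerate}
\item if \(b>0\) and \(\re\BB(p)\leq b\) for all \(p\), then
\(\#(\overline L\cap\Sing(\F))\geq N^2/b\);
\item if \(\re\BB(p)>0\) for all \(p\), then
\(\Sing(\F)\subset\overline L\).
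\end{enumerate}
\end{theorem}

Consider any plane foliation of degree \(d\) without invariant
algebraic curves whose eigenvalue ratios, real or not, satisfy
\(R^{-1}\leq|\lambda|\leq R\). By (1), each leaf closure contains at
least \((d+2)^2/(2+R+R^{-1})\) singular points. All indices of
\(\J_d\) equal \((d+2)^2/(d^2+d+1)\), so for \(\J_d\) the bound (1)
is an equality and recovers Gehlawat's count.

Theorem~\ref{thm:main} comes from an inequality for invariant sets.
A \emph{perfect invariant set} is a compact set \(K\) whose regular
part is nonempty, saturated and dense in \(K\), and has no isolated
point on any transversal. A singularity is \emph{exact} if the
foliation near it is defined by \(dg\), where \(g\) is holomorphic
with an isolated critical point.

\begin{theorem}\label{thm:index}
Let \(K\) be a perfect invariant set of a holomorphic foliation on a
compact complex surface. Suppose that each singularity in \(K\) is
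nondegenerate or exact; the other singularities are arbitrary. Then
\(\sum_{p\notin K}\BB(p)\) is a real number, and
\[
\sum_{p\notin K}\BB(p)\leq0 .
\]
\end{theorem}

On every projective surface, Corr\^ea and Reis constructed some open
sets of foliations with arbitrarily large lower bounds
\cite[Corollary~2]{CR}. Theorem~\ref{thm:index} makes the open set
dense and the bound maximal. We write \(\Fol(X,N)\) for the space of
foliations with normal bundle \(N\).

\begin{corollary}\label{cor:surface}
Let \(A\) be a very ample line bundle on a smooth projective surface
\(X\), and let \(N=A^{\otimes k}\) with \(k\geq5\). For every \(\F\)
in a dense open subset of \(\Fol(X,N)\) of full measure, every regular
leaf accumulates at all \(c_2(X)+K_X\cdot N+N^2\) singular points.
\end{corollary}

For finite pullbacks, the bound \(b_d\) of \cite[Sections~9--10]{CR}
is replaced by the following one. It is sharp on double-plane K3
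surfaces (Remark~\ref{rem:k3}).

\begin{theorem}\label{thm:pullback}
Let \(f:Y\to\PP^2\) be a finite morphism from a smooth projective
surface, unramified over \(\Sing(\J_d)\). Every regular leaf of
\(f^*\J_d\) accumulates at all \((d^2+d+1)\deg f\) points of
\(f^{-1}(\Sing(\J_d))\). The same holds, with the continuations of
these points, for all nearby foliations with the same normal bundle.
\end{theorem}

Our last application has no hypothesis on the singularities.

\begin{theorem}\label{thm:codim}
Let \(\F\) be a codimension one foliation with ample normal bundle on
a projective manifold of dimension \(n\geq2\). The closure of every
regular leaf contains a nonempty open subset of a codimension two
component of \(\Sing(\F)\).
\end{theorem}

For \(n\geq3\), Adachi and Brinkschulte proved Brunella's conjecture
that the closure meets \(\Sing(\F)\) \cite{AB,Br2}; the case of
\(\PP^n\) is due to Lins Neto \cite{LN2}. For \(n=2\),
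Theorem~\ref{thm:codim} contains the answer to the question of
\cite{CLS}.

The proof of Theorem~\ref{thm:index} has three steps. First, we glue
the Poincar\'e metrics of transversals with \(K\) removed into a metric
on \(N\) over \(X\setminus K\). The gluing errors are square integrable
for a complete pluriclosed metric of infinite volume. Second, a
transgression formula expresses the sum of the indices outside \(K\)
as a curvature integral. Third, we deform the metric, without changing
this integral, until the integrand has almost a fixed sign.

The second step is in the line of the residue arguments of
\cite{Br2,AB}. The third adapts Simpson's proof of the
Bogomolov--Gieseker inequality \cite{Simpson} to the Higgs bundle
\(N^{1/2}\oplus N^{-1/2}\) defined by the foliation, using the
perturbed equation of Uhlenbeck and Yau \cite{UY}. The formula for
\(\ddb\eta\) below, and its link with transverse hyperbolic metrics,
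go back to Demailly \cite{Demailly} and Touzet \cite{Touzet}.

One would like to know that, if all singularities are hyperbolic and
no compact curve is invariant, every leaf accumulates at every
singularity. We do not prove this. Theorem~\ref{thm:index} shows only
that, in a counterexample, some nonempty set of singularities has a
real nonpositive sum of indices. Nor do we treat invariant sets
containing saddle-nodes.

\section{Invariant sets and Baum--Bott indices}

Let \(X\) be a compact connected complex surface, and let \(\F\) be
defined by \(\omega\in H^0(X,\Omega^1_X\otimes N)\), with finite zero
set \(S\). Near \(p\in S\), trivialise \(N\) and write
\(d\omega=\beta\wedge\omega\), where \(\beta\) is a smooth
\((1,0)\)-form on a punctured ball. The Baum--Bott index and the
Baum--Bott formula are
\begin{equation}\label{eq:bb}
\BB(p)=-\frac1{4\pi^2}\int_{\mathbb S^3}\beta\wedge d\beta,
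\qquad \sum_{p\in S}\BB(p)=N^2,
\end{equation}
where \(\mathbb S^3\) is a small sphere about \(p\); see
\cite[Chapter~3]{Br1}. An exact singularity has index zero.

\begin{lemma}\label{lem:minimal}
The closure of every regular leaf contains a perfect invariant set or
an invariant compact curve.
\end{lemma}

\begin{proof}
The regular part of a leaf closure is saturated. Choose small disjoint
coordinate balls about the points of \(S\). No leaf lies in one of
them: the squared norm would attain its maximum on the closure at a
regular point, and it is strictly subharmonic on the plaque through
that point. So every leaf meets the compact complement of the balls.

By Zorn's lemma, a leaf closure therefore contains a minimal nonempty
closed saturated subset \(M\) of \(X\setminus S\). The points of \(M\)
which are not isolated on transversals form a closed saturated set.
If this set is \(M\), then \(\overline M\) is a perfect invariant set.
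If it is empty, then \(M\) is an analytic curve in \(X\setminus S\),
and \(\overline M\) is a compact curve by the Remmert--Stein theorem.
\end{proof}

Consider a Hermitian metric on \(N\) over an open set \(U\), and let
\(e^\varphi\) be the squared norm of a local frame. We denote the
metric by its weight \(\varphi\). The forms
\[
\eta=ie^\varphi\omega\wedge\bar\omega,\qquad
\Theta=\ddb\varphi,\qquad F=\Theta-\eta,\qquad
E=-\Theta\wedge\Theta+2\,\ddb\eta
\]
are real and smooth on all of \(U\), and \(\eta\geq0\). In a flow box
with transverse coordinate \(z\), we always use the frame in which
\(\omega=dz\).

A \emph{Bott form} is a smooth \((1,0)\)-form \(\gamma\) on
\(U\setminus S\) such that \(\partial\varphi-\gamma\) is a multiple of
\(dz\) in every flow box. Bott forms exist locally and can be glued by
partitions of unity.

\begin{lemma}\label{lem:identities}
For every Bott form, \(\partial\eta=\gamma\wedge\eta\) and
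\begin{equation}\label{eq:energy}
E=-F\wedge F+2i\gamma\wedge\bar\gamma\wedge\eta
=d\bigl(2i\gamma\wedge F-\gamma\wedge d\gamma\bigr)
\qquad\text{on }U\setminus S.
\end{equation}
\end{lemma}

\begin{proof}
In a flow box,
\(\partial\eta=\partial\varphi\wedge\eta=\gamma\wedge\eta\) and
\(\ddb\eta=(\Theta+i\gamma\wedge\bar\gamma)\wedge\eta\). Since
\(\eta\wedge\eta=0\), this gives the first expression for \(E\).
The form \(d(\partial\varphi-\gamma)=i\Theta-d\gamma\) is divisible by
\(dz\), so its square is zero. Hence
\(-\Theta\wedge\Theta=d(2i\gamma\wedge\Theta-\gamma\wedge d\gamma)\).
Adding \(2\,\ddb\eta=-2i\,d(\gamma\wedge\eta)\) gives the second.
\end{proof}

\section{Hyperbolic metrics near an invariant set}

Fix \(K\ne X\) as in Theorem~\ref{thm:index}, and put
\(U=X\setminus K\). The aim of this section is the following statement.

\begin{proposition}\label{prop:reference}
There are a metric \(\varphi_0\) on \(N|_U\), with forms
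\(\eta_0,\Theta_0,F_0,E_0\) and a Bott form \(\gamma\), and a complete
Hermitian form \(\alpha\) on \(U\), such that:
\begin{enumerate}
\item \(\partial\db\alpha=0\), and every component of \(U\) has
infinite volume;
\item \(\eta_0\) and \(F_0\) are bounded;
\item \(F_0\), \(\gamma\) and \(d\gamma\) are square integrable
outside a compact subset of \(U\);
\item \(\varphi_0=0\) in a suitable frame near each point of
\(S\cap U\).
\end{enumerate}
\end{proposition}

\subsection{Local models}

A conformal metric \(e^\varphi|dz|^2\) is called \emph{hyperbolic} if
\(\varphi_{z\bar z}=e^\varphi\). The Poincar\'e metric of an open set
is the complete hyperbolic metric on each of its components.

\begin{lemma}\label{lem:schwarz}
There is a function \(\delta\) on \((0,\infty)\), tending to zero at
infinity, with the following property. If \(\rho\) and \(e^u\rho\) are
hyperbolic metrics on a Riemann surface, and their closed balls of
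radius \(R\) about \(z\) are compact, then
\(|u(z)|+|du(z)|_\rho\leq\delta(R)\).
\end{lemma}

\begin{proof}
Each point within \(\rho\)-distance \(R/2\) of \(z\) is the centre of
an isometrically immersed hyperbolic disc of radius \(R/2\). The
Ahlfors--Schwarz lemma on this disc gives \(u\leq\delta_0\) at that
point, where \(\delta_0=\delta_0(R)\to0\) as \(R\to\infty\).
Symmetrically, \(u\geq-\delta_0\) on the \(e^u\rho\)-ball of radius
\(R/2\). Thus \(|u|\leq\delta_0\) on the \(\rho\)-ball of radius
\(e^{-\delta_0/2}R/2\). The \(\rho\)-Laplacian of \(u\) is a constant
multiple of \(e^u-1\), so the interior gradient estimate on the
immersed disc bounds \(du(z)\).
\end{proof}

A \emph{model} on an open set \(W\) is a metric on \(N\) over
\(W\setminus K\) with the following properties in every flow box. It
depends only on \(z\), it is hyperbolic, and near each point \(b\) of
\(K\) on the transversal it satisfies
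\begin{equation}\label{eq:cusp}
e^{\varphi(z)}\geq c\,|z-b|^{-2}\bigl(\log|z-b|\bigr)^{-2}
\end{equation}
for some \(c>0\). For a model, \(\Theta=\eta\). A flow box with
transversal disc \(T\) carries a model, namely the Poincar\'e metric of
\(T\setminus K\), because this dominates the Poincar\'e metric of
\(T\setminus\{b\}\). When \(u\) is a difference of models, \(|du|\) is
measured transversally in one of them.

\begin{lemma}\label{lem:two}
Let \(u=\varphi_1-\varphi_2\) be the difference of two models on a flow
box. Then \(|u|+|du|\) tends to zero at \(K\). Extended by zero on
\(K\), the function \(u^2\) is plurisubharmonic. Off \(K\),
\begin{equation}\label{eq:psh}
\ddb(u^2)\geq c\,(u^2+|du|^2)\,\eta_1,
\end{equation}
where \(c>0\) depends only on a bound for \(|u|\).
\end{lemma}

\begin{proof}
By \eqref{eq:cusp}, a path tending to a point \(b\in K\) has infinite
length, and the distance from \(z\) to a small fixed circle about \(b\)
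tends to infinity as \(z\to b\). So Lemma~\ref{lem:schwarz} applies,
with \(R\to\infty\) as \(z\to b\). Off \(K\) we have
\[
\ddb(u^2)=2i\partial u\wedge\db u+2u(1-e^{-u})\eta_1,
\]
which gives \eqref{eq:psh}. A continuous nonnegative function which is
plurisubharmonic outside its zero set is plurisubharmonic.
\end{proof}

A \emph{saddle} is a nondegenerate singularity with negative real
eigenvalue ratio.

\begin{lemma}\label{lem:nodes}
If \(p\in S\cap K\) is not a saddle, some neighbourhood of \(p\)
carries a model.
\end{lemma}

\begin{proof}
Suppose that \(p\) is exact, with first integral \(g\) and \(g(p)=0\).
Choose a Milnor neighbourhood, mapped by \(g\) onto a disc \(\Delta\)
with connected nonzero fibres. Since \(K\) is perfect, it contains
nonzero fibres tending to \(g^{-1}(0)\). Since \(g\) is open, it also
contains \(g^{-1}(0)\). So \(K=g^{-1}(A)\) locally, with \(A\) closed,
and we pull back the Poincar\'e metric of \(\Delta\setminus A\).

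Otherwise the Poincar\'e--Dulac theorem \cite[Chapter~I]{IY} gives a
generator
\[
x\partial_x+\lambda y\partial_y\quad(\lambda\notin(-\infty,0])
\qquad\text{or}\qquad
x\partial_x+(ny+x^n)\partial_y\quad(n\geq1).
\]
A constant multiple of this field has a real flow which contracts
\(\C^2\) to the origin. Take a small neighbourhood \(B\) preserved by
the positive flow. Any path in a leaf can be pushed into \(B\), so each
leaf in \(\C^2\) meets \(B\) in a connected set. Hence \(K\cap B\) is
the trace of a closed invariant subset of \(\C^2\), which we still
call \(K\).

On the universal cover of the complement of the separatrices, the first
integral
\[
\zeta=\log y-\lambda\log x
\qquad\text{or}\qquad
\zeta=y/x^n-\log x
\]
is a submersion onto \(\C\) with connected fibres. The deck group acts
on \(\zeta\) by the translations \(2\pi i\) and, in the first case,
\(2\pi i\lambda\). The set \(K\) corresponds to a closed set
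\(A\subset\C\) invariant under these translations, and \(A\) is
nonempty because \(K\) is perfect. The Poincar\'e metric of
\(\C\setminus A\) descends, and satisfies \eqref{eq:cusp} off the
separatrices.

It also satisfies \eqref{eq:cusp} along the separatrices. In the linear
case, fix \(a\in A\) and compare with
\(\C\setminus(a+2\pi i\mathbb Z)\) and
\(\C\setminus(a+2\pi i\lambda\mathbb Z)\). In the resonant case, use
the lower bound \(c|d\zeta|/(|\zeta|\log|\zeta|)\) for the length
element near infinity. So we have a model whenever \(K\) contains the
separatrices. This is automatic, since every other leaf accumulates on
them, unless the field is linear with \(\lambda>0\).

If \(\lambda>0\) is irrational, \(A\) is a union of vertical lines.
When \(\{y=0\}\not\subset K\), its complement has a component
\(\{\re\zeta<c\}\). There we use instead the Poincar\'e metric of the
disc \(\{|y/x^\lambda|<e^c\}\), which is invariant under rotations and
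extends across the axis. The other axis is treated in the same way.

If \(\lambda=m/n\) in lowest terms, \(K\) is the inverse image under
\(y^n/x^m\) of an infinite closed subset of \(\PP^1\). On its
complement we use the complete hyperbolic orbifold metric, with orders
\(n\) at \(0\) and \(m\) at \(\infty\) when these points are present.
It dominates the metric of a thrice-punctured sphere, which gives
\eqref{eq:cusp}.
\end{proof}

\subsection{A background metric}

About each \(p\in S\cap K\) choose coordinates \((x,y)\) on a bidisc of
radius two, with the bidiscs disjoint. At a saddle we choose them so
that the axes are the separatrices and \(\F\) is generated by
\[
x\partial_x-(\mu+g)\,y\,\partial_y,
\qquad \mu>0,\quad g(0,0)=0,\quad |g|\leq\mu/100 .
\]
On the unit bidisc put \(s=-\log|x|\) and \(t=-\log|y|\), and let
\[
\omega_x=\ddb(-\log s),\qquad \omega_y=\ddb(-\log t),\qquad
\omega_P=\omega_x+\omega_y .
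\]
These are cusp metrics. The K\"ahler form \(\omega_P\) has finite
volume on \(B'=\{|x|,|y|<1/3\}\).

Let \(\psi\) be a regularised maximum of \(-\log s\) and \(-\log t\),
equal to the maximum when they differ by at least one. It is smooth on
the punctured bidisc and tends to \(-\infty\) at \(p\). The partial
derivatives \(\psi_1,\psi_2\) of the regularised maximum are
nonnegative and have sum one, and convexity gives
\begin{equation}\label{eq:psi}
i\partial\psi\wedge\db\psi\leq\psi_1\omega_x+\psi_2\omega_y
\leq\ddb\psi\leq C\omega_P .
\end{equation}

Every compact complex surface has a Hermitian form \(\omega_G\) with
\(\partial\db\omega_G=0\) \cite{Gauduchon}. Cut off each \(\psi\)
outside \(B'\), and add \(\ddb\) of the resulting functions to a large
multiple of \(\omega_G\). We obtain a Hermitian form \(\hat\omega\) on
\(X\setminus(S\cap K)\) with \(\partial\db\hat\omega=0\), which
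dominates a positive multiple of \(\omega_G\). By \eqref{eq:psi} it is
complete and has finite volume, and
\(\ddb\psi\leq\hat\omega\leq C\omega_P\) on \(B'\).

\subsection{Saddles}

A saddle need not be linearisable, and we replace the model by an
average of multivalued ones. Let \(p\in K\) be a saddle. Put
\(\xi=\log x\) and
\[
\Gamma_a=\{\xi:|\im\xi|<-a\re\xi\},\qquad T=\{x=1,\ |y|<1\}.
\]
For \(\xi\in\Gamma_4\) and \(|y|<1\), lift the segment from \(\xi\) to
\(0\) to a leaf, by solving \(dy=-(\mu+g)y\,d\xi\). Along the lift
\(|x|\) increases and \(|y|\) decreases exponentially, so
\(\int(|x|+|y|)|d\xi|\) is uniformly bounded. The endpoint
\(\pi(\xi,y)\in T\) is a holomorphic first integral. The equation and
its variational equation give
\begin{equation}\label{eq:pi}
\pi=ye^{\mu\xi+O(1)},\qquad
\partial\pi/\partial y=e^{\mu\xi+O(1)} .
\end{equation}
Since \(K\) is perfect, it has points off the axes which tend to \(p\).
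Their images under \(\pi\) tend to \(0\), so \(K\) contains
\(\{y=0\}\). By symmetry it contains both axes.

For each branch \(\xi\) of \(\log x\) with values in \(\Gamma_4\), let
\(\varphi_\xi\) be the pullback by \(\pi\) of the Poincar\'e metric of
\(T\setminus K\). It is a model on its domain.

\begin{lemma}\label{lem:saddle}
The following hold uniformly over branches with values in \(\Gamma_3\).
\begin{enumerate}
\item \(\omega_P\leq C(\eta_\xi+\hat\omega)\) on \(B'\setminus K\).
\item If \(u=\varphi_\xi-\varphi_{\xi'}\), then \(|u|+|du|\) tends to
zero uniformly as \(x\to0\).
\item If \(\varphi\) is a model near \((0,y_0)\), where \(0<|y_0|<1\),
and \(u=\varphi_\xi-\varphi\), then \(|u|+|du|\) is bounded near that
point.
\end{enumerate}
\end{lemma}

\begin{proof}
The metric of \(T\setminus K\) dominates that of
\(T\setminus\{0\}\). By \eqref{eq:pi}, for \(\xi\in\Gamma_4\) and
\(s\geq1\),
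\begin{equation}\label{eq:lower}
\eta_\xi\geq c\,\frac{i\vartheta\wedge\bar\vartheta}{(s+t)^2},
\qquad \vartheta=\frac{dy}y+(\mu+g)\,d\xi .
\end{equation}
If \(\psi_1\geq1/2\), then \(s\leq et\) and
\(\omega_x\leq2\hat\omega\). Writing \(dy/y\) in terms of \(\vartheta\)
and \(d\xi\) gives \(\omega_y\leq C(\eta_\xi+\omega_x)\). The case
\(\psi_2\geq1/2\) is symmetric. This proves (1).

Let \(h\) be the holonomy of \(\{y=0\}\) on \(T\). Since
\(|h'(0)|=1\), the iterates \(h^k\) with \(|k|\leq s\) are defined on
\(\{|z|\leq c/s\}\) for large \(s\), and change moduli there by a
factor of at most two. For one such \(k\) we have
\(\pi(\xi',y)=h^k(\pi(\xi,y))\). This holds for small \(y\) by homotopy
invariance of holonomy, and then for \(|y|<1\) by analytic
continuation. So \(u\) compares the Poincar\'e metric of
\(T\setminus K\) with its pullback by \(h^k\), at a point of modulus
\(O(e^{-\mu s})\). Comparison with \(T\setminus\{0\}\) shows that, in
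both metrics, the distance from this point to the circle \(|z|=c/s\)
tends to infinity with \(s\). Both metrics are complete at \(K\).
Lemma~\ref{lem:schwarz} gives (2).

For (3), restrict both metrics to a horizontal disc \(\{y=y_1\}\), with
\(y_1\) near \(y_0\), and lift them to the part of \(\Gamma_4\) where
\(s\) is large. By \eqref{eq:cusp} and \eqref{eq:lower}, both dominate
\(c|d\xi|^2/s^2\), and both are complete at \(K\). The Euclidean disc
of radius \(s/10\) about a point of \(\Gamma_3\) lies in \(\Gamma_4\).
So Lemma~\ref{lem:schwarz} applies with a fixed radius.
\end{proof}

Fix a smooth function \(k\geq0\), supported in \((-1,1)\) and equal to
one on \([-1/2,1/2]\). For \(s\geq10\) put
\[
\kappa(\xi)=\frac{k(\im\xi/s)}
{\sum_{m\in\mathbb Z}k((\im\xi+2\pi m)/s)},\qquad
\tilde\kappa(\xi)=\frac{k(\im\xi/2s)}{s},\qquad
\varphi_p=\sum_{e^\xi=x}\kappa(\xi)\,\varphi_\xi .
\]
Over each point, \(O(s)\) branches contribute and the weights
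\(\kappa\) have sum one. Measured in \(\omega_x\), the derivatives of
\(\kappa\) of order at most two are \(O(\tilde\kappa)\), and those of
\(\tilde\kappa\) are \(O(1/s)\).

For any locally finite convex combination
\(\varphi=\sum w_a\varphi_a\), fix an index \(b\) and put
\(u_{ab}=\varphi_a-\varphi_b\). Then
\begin{equation}\label{eq:glue}
\Theta=\sum_aw_a\Theta_a+i\sum_a\bigl(\partial w_a\wedge\db u_{ab}
+\partial u_{ab}\wedge\db w_a+u_{ab}\,\partial\db w_a\bigr).
\end{equation}
For \(\varphi_p\), the first sum is at least \(\eta_p\), by convexity
of the exponential. By Lemma~\ref{lem:saddle}(1) and (2), the second is
\(o(1)(\eta_p+\hat\omega)\) as \(x\to0\). On a sufficiently small
neighbourhood of \(p\) in \(B'\), therefore,
\begin{equation}\label{eq:saddle-positive}
\Theta_p\geq\tfrac12\eta_p-\hat\omega .
\end{equation}

\subsection{Gluing}

\begin{proof}[Proof of Proposition~\ref{prop:reference}]
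Cover \(K\) by finitely many open sets \(W_j\), carrying metrics
\(\varphi_j\), as follows. About the points of \(S\cap K\) take small
disjoint neighbourhoods containing no other singularity. They carry the
models of Lemma~\ref{lem:nodes}, or the averages \(\varphi_p\)
satisfying \eqref{eq:saddle-positive}. Cover the rest of \(K\) by flow
boxes with their models. Add the open set \(U\), with any smooth metric
satisfying (4). For a subordinate partition of unity \((\chi_j)\) on
\(X\), put \(\varphi_0=\sum\chi_j\varphi_j\). Then (4) holds.

The function attached to \(U\) has compact support in \(U\). All
estimates below are made outside that support, and for the moment norms
refer to \(\hat\omega+\eta_0\).

\emph{Pointwise estimates.}
Expanding the averages gives \(\varphi_0=\sum w_a\varphi_a\), where
each \(\varphi_a\) is a model and \(w_a\) is \(\chi_j\) or
\(\chi_j\kappa(\xi)\). Choose cutoffs \(\tilde\chi_j\) with compact
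support in \(W_j\), equal to one on the support of \(\chi_j\). Let
\(\tilde w_a\) be \(\tilde\chi_j\) or
\(\tilde\chi_j\tilde\kappa(\xi)\), accordingly.

The supports of two different \(\tilde\chi_j\) meet in a compact subset
of \(X\setminus S\). Hence Lemmas~\ref{lem:two} and \ref{lem:saddle}
bound \(|u_{ab}|+|du_{ab}|\) uniformly on the support of
\(\tilde w_a\tilde w_b\). In particular, the forms \(\eta_a\) which
occur are uniformly comparable with \(\eta_0\). By
Lemma~\ref{lem:saddle}(1),
\[
w_a+|dw_a|+|\partial\db w_a|\leq C\tilde w_a,
\qquad \sum_a\tilde w_a\leq C .
\]
The form \(\gamma=\sum_au_{ab}\,\partial w_a\) does not depend on
\(b\). It is a Bott form, since
\(\partial\varphi_0-\gamma=\sum w_a\partial\varphi_a\). After changing
it on a compact subset of \(U\), we extend it to a Bott form on
\(U\setminus S\). Now use \eqref{eq:glue} and \(\Theta_a=\eta_a\), and
average over \(b\) with weights \(w_b\). This gives
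\begin{equation}\label{eq:Q}
|F_0|^2+|\gamma|^2+|d\gamma|^2\leq CQ,\qquad
Q=\sum_{a,b}\tilde w_a\tilde w_b\bigl(u_{ab}^2+|du_{ab}|^2\bigr)\leq C.
\end{equation}

\emph{Integrability of \(Q\).}
The volume form is \(\hat\omega^2+2\eta_0\wedge\hat\omega\), and
\(\hat\omega\) has finite volume. By \eqref{eq:psh}, it suffices to
show that
\[
\sum_{a,b}\int_U\tilde w_a\tilde w_b\,\ddb(u_{ab}^2)\wedge\hat\omega
<\infty .
\]
There are finitely many terms involving no saddle. Each is finite,
since the plurisubharmonic function \(u_{ab}^2\) has locally finite
Laplacian mass across \(K\).

For the terms involving a given saddle, replace \(\hat\omega\) by
\(C\omega_P\). Insert a cutoff \(\chi(\log(s+t)-n)\), where \(\chi\)
equals one on \((-\infty,0]\) and zero on \([1,\infty)\). It vanishes
near the axes, and its first two derivatives are bounded in
\(\omega_P\), uniformly in \(n\). Each term now has compact support on
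the covering defined by \(\xi\), so we may move \(\ddb\) onto the
weights. The \(u_{ab}\) are bounded, and so is the sum over \(a,b\) of
the \(\omega_P\)-norms of the differentiated weights. The result is at
most \(C\int_{B'}\omega_P^2\), independently of \(n\). Thus \(Q\) is
integrable.

\emph{The form \(\alpha\).}
Apply \eqref{eq:glue} to \(\varphi_0=\sum\chi_j\varphi_j\). By
\eqref{eq:saddle-positive}, the first sum is at least
\(c\eta_0-\hat\omega\). In the second, the differences of the
\(\varphi_j\) and their differentials are bounded for
\(\hat\omega+\eta_0\), while the derivatives of the \(\chi_j\) are
bounded for \(\hat\omega\). By Cauchy--Schwarz, this sum is at least
\(-\tfrac c2\eta_0-C\hat\omega\). Hence, for a large constant \(M\),
\[
\alpha=M\hat\omega+\Theta_0
\]
is a Hermitian form on \(U\), comparable with \(\hat\omega+\eta_0\).
It satisfies \(\partial\db\alpha=0\), and (2) and (3) follow from
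\eqref{eq:Q}.

A path of finite \(\alpha\)-length converges in
\(X\setminus(S\cap K)\), since \(\hat\omega\) is complete. Near a
regular point of \(K\), the form \(\eta_0\) is comparable with the model
of a flow box. By \eqref{eq:cusp} the limit is not in \(K\). So
\(\alpha\) is complete.

\emph{Infinite volume.}
Let \(U'\) be a component of \(U\). As \(X\setminus S\) is connected,
\(U'\) has a regular boundary point. Take a flow box centred there,
with model \(\varphi\). Let \(G\) be the trace of \(U'\) on a small disc
\(\Delta\) about the centre of the transversal. Since
\(\alpha^2\geq c\,\eta_0\wedge\hat\omega\), it suffices to prove that
\(G\) has infinite area for \(\varphi\).

Otherwise the Riesz measure of \(\varphi\) on \(G\) is finite, and its
logarithmic potential \(v\) is bounded above on \(\Delta\). The function
\(\varphi-v\) is harmonic on \(G\). By \eqref{eq:cusp}, it is at least
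\(-\log|z-b|-C_b\) near each \(b\in K\cap\Delta\). Extended by
\(+\infty\) outside \(G\), it is therefore superharmonic on \(\Delta\).
Its Riesz measure has an atom of mass at least \(2\pi\) at every point
of \(K\cap\Delta\). These points accumulate at the centre because \(K\)
is perfect, and this is a contradiction.
\end{proof}

\section{The index inequality}

We keep the data of Proposition~\ref{prop:reference}, and norms now
refer to \(\alpha\). For a real \((1,1)\)-form \(\beta\), define
\(\Lambda\beta\) by \(\beta\wedge\alpha=(\Lambda\beta)\alpha^2\). If
\(\beta_1,\beta_2\) are its eigenvalues, then
\(\Lambda\beta=(\beta_1+\beta_2)/2\) and
\(\beta\wedge\beta=\beta_1\beta_2\alpha^2\). Hence
\begin{equation}\label{eq:algebra}
\beta\wedge\beta\leq(\Lambda\beta)^2\alpha^2,\qquad
(\beta_1^2+\beta_2^2)\,\alpha^2
=4(\Lambda\beta)^2\alpha^2-2\beta\wedge\beta .
\end{equation}
By completeness, there are compactly supported functions \(\chi_n\),
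with \(0\leq\chi_n\leq1\) and \(|d\chi_n|\leq1\), eventually equal to
one on each compact subset of \(U\). If a three-form \(\tau\) is
integrable outside a compact set, then
\(\int d\chi_n\wedge\tau\to0\).

\begin{lemma}\label{lem:residue}
The form \(E_0\) is integrable, and
\(\displaystyle\int_UE_0=-4\pi^2\sum_{p\in S\cap U}\BB(p)\).
\end{lemma}

\begin{proof}
Integrability follows from the first expression in \eqref{eq:energy}.
The primitive \(\Xi=2i\gamma\wedge F_0-\gamma\wedge d\gamma\) is
integrable outside a compact set. Apply Stokes' formula to
\(\chi_n\Xi\) outside small balls \(B_p\) about the points of
\(S\cap U\), and let \(n\to\infty\). The integral of \(E_0\) outside
the balls is \(-\sum_p\int_{\partial B_p}\Xi\).

Near \(p\) we have \(\varphi_0=0\). Hence
\(d\omega=\gamma\wedge\omega\) and
\(\Xi=-2i\partial\eta_0-\gamma\wedge d\gamma\). The first term is
smooth at \(p\), so its integral tends to zero as the ball shrinks.
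The second gives \(\BB(p)\) by \eqref{eq:bb}.
\end{proof}

For the metric \(\varphi_0+u\) we write \(\eta_u=e^u\eta_0\) and
\[
F_u=F_0+\ddb u-(e^u-1)\eta_0,
\]
and similarly \(\Theta_u\) and \(E_u\).

\begin{lemma}\label{lem:solve}
For each \(\varepsilon>0\) there is a bounded smooth function
\(u=u_\varepsilon\) on \(U\) such that
\[
\Lambda F_u=\varepsilon u,\qquad u,\ du,\ F_u\in L^2 .
\]
Moreover, \(\|\varepsilon u_\varepsilon\|_{L^2}\to0\) as
\(\varepsilon\to0\).
\end{lemma}

\begin{proof}
Put \(f=\Lambda F_0\), which is bounded and square integrable. The
equation reads
\[
\Lambda\,\ddb u=(e^u-1)\Lambda\eta_0+\varepsilon u-f .
\]
Its right side is increasing in \(u\), and the constants
\(\pm\varepsilon^{-1}\sup|f|\) are a supersolution and a subsolution.
On any smooth relatively compact open subset of \(U\), there is
therefore a solution between these constants with zero boundary values.

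For such a solution, \(\int\ddb(u^2)\wedge\alpha=0\). Indeed,
\(\partial\db\alpha=0\), and both \(u^2\) and its differential vanish
on the boundary. Multiplying the equation by \(u\), and using
\(u(e^u-1)\geq0\), gives
\begin{equation}\label{eq:apriori}
c\|du\|^2+\varepsilon\|u\|^2\leq\langle u,f\rangle,
\end{equation}
where \(c>0\) is an absolute constant. Exhaust \(U\) by such open sets.
By interior estimates and weak compactness in \(L^2\), a subsequence
converges to a bounded smooth solution on \(U\) which satisfies
\eqref{eq:apriori}.

Let \(\beta=\ddb u\). The equation shows that \(\Lambda\beta\in L^2\).
Stokes' formula gives
\[
\int\chi_n^2\,\beta\wedge\beta
=-2\int\chi_n\,d\chi_n\wedge i\db u\wedge\beta .
\]
With \eqref{eq:algebra}, we obtain
\(\|\chi_n\beta\|^2\leq C\|\Lambda\beta\|^2+C\|du\|\,\|\chi_n\beta\|\).
Thus \(\beta\in L^2\), and so \(F_u\in L^2\).

Finally, \(v_\varepsilon=\varepsilon u_\varepsilon\) satisfies
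\[
c\,\varepsilon^{-1}\|dv_\varepsilon\|^2+\|v_\varepsilon\|^2
\leq\langle v_\varepsilon,f\rangle .
\]
So \(v_\varepsilon\) is bounded in \(L^2\) and
\(\|dv_\varepsilon\|\to0\). Any weak limit is locally constant and
square integrable. It is zero, since every component of \(U\) has
infinite volume. Hence
\(\|v_\varepsilon\|^2\leq\langle v_\varepsilon,f\rangle\to0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
If \(K=X\), the sum is empty. Otherwise, by Lemma~\ref{lem:residue}, it
suffices to show that the real number \(\int_UE_0\) is nonnegative.

Take \(u=u_\varepsilon\). By the definition of \(E\), we have
\(E_u-E_0=d\tau\), where
\begin{align*}
\tau&=-i\db u\wedge(\Theta_u+\Theta_0)+2i\db(\eta_u-\eta_0)\\
&=-i\db u\wedge(F_u+F_0)+i(e^u-1)\,\db u\wedge\eta_0
+2i(e^u-1)\,\db\eta_0 .
\end{align*}
Recall that \(u\) and \(\eta_0\) are bounded and that
\(\db\eta_0=\bar\gamma\wedge\eta_0\). So each term in the last line is
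a product of two square integrable factors, and \(\tau\) is integrable.

By \eqref{eq:energy} and \eqref{eq:algebra},
\[
E_u\geq-F_u\wedge F_u\geq-(\varepsilon u)^2\alpha^2
\]
on \(U\setminus S\), and hence on \(U\). Therefore
\[
\int\chi_nE_0=\int\chi_nE_u+\int d\chi_n\wedge\tau
\geq-\int(\varepsilon u)^2\alpha^2+\int d\chi_n\wedge\tau .
\]
Let \(n\to\infty\), and then \(\varepsilon\to0\).
Lemma~\ref{lem:solve} gives \(\int_UE_0\geq0\).
\end{proof}

\section{Counting singularities}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:minimal}, \(\overline L\) contains a perfect
invariant set \(K\). Put \(P=K\cap S\). By \eqref{eq:bb} and
Theorem~\ref{thm:index}, the number
\[
\sum_{p\in P}\BB(p)=N^2-\sum_{p\notin K}\BB(p)
\]
is real and at least \(N^2\). Taking real parts gives (1). Under the
hypothesis of (2), a nonempty set of singularities cannot have a
nonpositive sum of indices, so \(P=S\).
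\end{proof}

The reality of the sum gives a second criterion, which also covers
invariant curves. Suppose that the singularities are nondegenerate with
distinct eigenvalues. A \emph{marked point} is a singularity together
with one of its two eigenlines. Its \emph{index} is the other
eigenvalue divided by the eigenvalue of that line.

\begin{proposition}\label{prop:criterion}
Suppose that \(N\) is ample and that no nonempty proper set of marked
points has a real sum of indices. Then every regular leaf accumulates
at every singularity.
\end{proposition}

\begin{proof}
The hypothesis, applied to single marked points, shows that all
singularities are hyperbolic. Consider the two cases of
Lemma~\ref{lem:minimal}.

If the leaf closure contains a perfect invariant set \(K\), the marked
points outside \(K\) have a real sum of indices, by
Theorem~\ref{thm:index}. So \(K\) contains all the singularities or
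none. The latter would give \(N^2\leq0\).

If it contains an invariant compact curve \(C\), the branches of \(C\)
at the singularities determine a set of marked points. By the
Camacho--Sad formula \cite[Chapter~3]{Br1}, their sum of indices is
\(C^2\) minus twice the number of nodes of \(C\). So this set contains
all the marked points or none. In the latter case \(C\) lies in the
regular locus, so \(N|_C\) is flat, contrary to ampleness.
\end{proof}

The use of nonreal sums of indices against invariant curves is due to
Lins Neto \cite{LN1}.

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
The bundle \(\Omega^1_X\otimes A^{\otimes2}\) is globally generated.
Since \(k\geq5\), sections in \(V=H^0(X,\Omega^1_X\otimes N)\) can
therefore be given arbitrary one-jets at two points, or an arbitrary
two-jet at one point and an arbitrary value at another. The sections
whose zeros are nondegenerate with distinct eigenvalues form a nonempty
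Zariski open set \(V^0\). The number of their zeros is
\(c_2(\Omega^1_X\otimes N)=c_2(X)+K_X\cdot N+N^2\).

Consider the triples \((\omega,m,m')\), where \(m,m'\) are tangent
lines at distinct points of \(X\), and \(\omega\in V\) vanishes at both
points and has \(m,m'\) as eigenlines. These are independent linear
conditions on \(\omega\). The triples thus form a vector bundle over an
irreducible variety, and their part over \(V^0\) is a connected
covering of \(V^0\).

Among the sections with a generator
\(x^2\partial_x+y\partial_y+O(3)\) at a fixed point, Sard's theorem
gives one, \(\omega_*\), whose other zeros are nondegenerate. Let
\(\omega_j\in V^0\) tend to \(\omega_*\). Two zeros of \(\omega_j\) tend
to the degenerate zero, and each has one eigenvalue tending to zero.
The indices of the two corresponding marked points tend to infinity.
All other indices stay bounded.

On a small open subset of \(V^0\), fix a nonempty proper set
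\(\mathcal A\) of marked points, varying continuously. Suppose that its
sum of indices is constant. As there are at least two singularities, we
can choose \(m\in\mathcal A\) and \(m'\notin\mathcal A\) at distinct
singularities. By connectedness of the covering, we can continue the
sum analytically to each \(\omega_j\) so that \(m\) and \(m'\) become
the two marked points with large index. The sum is still the same
constant, but exactly one of its terms tends to infinity. This is
impossible.

So each such sum is a nonconstant holomorphic function, and it is real
only on a proper real analytic subset. The hypothesis of
Proposition~\ref{prop:criterion} therefore holds on a dense open set of
full measure.
\end{proof}

\section{Finite pullbacks and K3 surfaces}

The foliation \(\J_d\) has no invariant algebraic curve
\cite{Jouanolou}. Its symmetries permute its \(d^2+d+1\) singularities
transitively. These are hyperbolic, and at \([1:1:1]\) a generator has
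linear part of trace \(-(d+2)\) and determinant \(d^2+d+1\)
\cite[Section~6]{CR}. So every index equals \((d+2)^2/(d^2+d+1)\).

\begin{proof}[Proof of Theorem~\ref{thm:pullback}]
Since \(\J_d\) has no invariant algebraic curve, neither has
\(f^*\J_d\), and the pullback of a defining form has isolated zeros
\cite[Section~9]{CR}. The points of \(P=f^{-1}(\Sing(\J_d))\) are
hyperbolic and have positive index. Every other singularity lies over a
regular point. It is therefore exact, and has index zero.

By Lemma~\ref{lem:minimal}, each leaf closure contains a perfect
invariant set \(K\). All indices are nonnegative, so
Theorem~\ref{thm:index} shows that those outside \(K\) vanish. Hence
\(P\subset K\).

For the perturbations we use \cite[Theorem~1]{CR}. It says the
following. Let \(P\) be a set of hyperbolic singularities, and let
\(D\) be a compact curve in the regular locus with Stein complement. If
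each leaf meeting \(D\) accumulates at \(r\) or more points of \(P\),
then each regular leaf of each nearby foliation accumulates at \(r\) or
more of their continuations. We take \(r=\#P\), and for \(D\) an ample
curve avoiding the singularities.
\end{proof}

\begin{remark}\label{rem:k3}
Let \(f\) be the double cover branched over a general sextic. The
surface is K3. The pullback has \(2(d^2+d+1)\) hyperbolic
singularities, and \(6(d+5)\) Morse singularities over the tangencies of
the sextic with \(\J_d\) \cite[Section~10]{CR}.

The Julia set \(J\) of \(\J_d\) is closed, invariant and nowhere dense
\cite[Theorem~1.1 and Corollary~1.2]{G2}. Each simple tangency is
locally an open function of the sextic. For a dense open set of
sextics, all tangencies therefore lie outside \(J\). A leaf in
\(f^{-1}(J)\) then accumulates at exactly \(2(d^2+d+1)\) singular
points. Thus Theorems~\ref{thm:pullback} and \ref{thm:main}(1) are
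sharp, and the strict inequality in Theorem~\ref{thm:main}(2) cannot be
weakened.
\end{remark}

\section{Foliations of codimension one}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Let \(Z\) be the singular set and \(L\) a regular leaf. Suppose that
\(\overline L\) meets each codimension two component of \(Z\) in a
nowhere dense set. Embed the manifold in a projective space, and
consider its sections \(Y\) by linear subspaces of codimension \(n-2\).

A general \(Y\) is a smooth connected surface. It meets \(Z\)
transversally, in finitely many smooth points of the codimension two
components. Tangency with \(\F\) at a given regular point is a
condition of codimension two on the subspaces through that point. So a
general \(Y\) has finitely many tangencies.

The sections meeting \(L\) transversally at some point form a nonempty
open set. Each point of \(Y\cap Z\) is locally a submersive function of
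the subspace. We can therefore choose a general \(Y\) which meets \(L\)
transversally at some point and satisfies
\(Y\cap Z\cap\overline L=\varnothing\).

The induced foliation on \(Y\) has normal bundle \(N|_Y\), and has a
leaf \(L'\subset L\). All singularities in \(\overline{L'}\) are
tangencies, so they are exact and have index zero. If
\(\overline{L'}\) contained a perfect invariant set, then
Theorem~\ref{thm:index} and \eqref{eq:bb} would give
\((N|_Y)^2\leq0\), contrary to ampleness.

By Lemma~\ref{lem:minimal}, \(\overline{L'}\) therefore contains an
invariant compact curve. This curve avoids \(Z\), and the local first
integrals of \(\F\) are constant on its branches. Hence \(N\) is flat
on its normalisation, which again contradicts ampleness.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. Adachi and J. Brinkschulte,
\emph{Dynamical aspects of foliations with ample normal bundle},
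arXiv:2105.10226.

\bibitem{AD} A. Alvarez and B. Deroin,
\emph{Structural stability of the Jouanolou foliation of degree 2},
arXiv:2303.09313.

\bibitem{Br1} M. Brunella,
\emph{Birational geometry of foliations},
IMPA Monographs 1, Springer, 2015.

\bibitem{Br2} M. Brunella,
\emph{On the dynamics of codimension one holomorphic foliations with
ample normal bundle}, arXiv:0706.1546.

\bibitem{CF} C. Camacho and L. H. de Figueiredo,
\emph{The dynamics of the Jouanolou foliation on the complex projective
2-space}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem{CLS} C. Camacho, A. Lins Neto and P. Sad,
\emph{Minimal sets of foliations on complex projective spaces},
Publ. Math. IH\'ES 68 (1988).

\bibitem{CR} M. Corr\^ea and F. Reis,
\emph{Singularities in leaf closures on complex surfaces},
arXiv:2611.12402.

\bibitem{Demailly} J.-P. Demailly,
\emph{On the Frobenius integrability of certain holomorphic
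\(p\)-forms}, Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem{Gauduchon} P. Gauduchon,
\emph{Le th\'eor\`eme de l'excentricit\'e nulle},
C. R. Acad. Sci. Paris 285 (1977).

\bibitem{G1} S. Gehlawat,
\emph{Structural stability of the Jouanolou foliations in every
degree}, arXiv:2609.35597.

\bibitem{G2} S. Gehlawat,
\emph{The Fatou--Julia decomposition of potential-compatible foliations
in \(\PP^2\)}, arXiv:2612.26468.

\bibitem{IY} Yu. Ilyashenko and S. Yakovenko,
\emph{Lectures on analytic differential equations},
Graduate Studies in Mathematics 86, Amer. Math. Soc., 2008.

\bibitem{Jouanolou} J.-P. Jouanolou,
\emph{\'Equations de Pfaff alg\'ebriques},
Lecture Notes in Mathematics 708, Springer, 1979.

\bibitem{LN1} A. Lins Neto,
\emph{Algebraic solutions of polynomial differential equations and
foliations in dimension two}, Holomorphic dynamics,
Lecture Notes in Mathematics 1345, Springer, 1988.

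\bibitem{LN2} A. Lins Neto,
\emph{A note on projective Levi flats and minimal sets of algebraic
foliations}, Ann. Inst. Fourier 49 (1999).

\bibitem{LR} F. Loray and J. C. Rebelo,
\emph{Minimal, rigid foliations by curves on \(\C\PP^n\)},
J. Eur. Math. Soc. 5 (2003).

\bibitem{Simpson} C. T. Simpson,
\emph{Constructing variations of Hodge structure using Yang--Mills
theory and applications to uniformization},
J. Amer. Math. Soc. 1 (1988).

\bibitem{Touzet} F. Touzet,
\emph{On the structure of codimension 1 foliations with pseudoeffective
conormal bundle}, arXiv:1404.6985.

\bibitem{UY} K. Uhlenbeck and S.-T. Yau,
\emph{On the existence of Hermitian--Yang--Mills connections in stable
vector bundles}, Comm. Pure Appl. Math. 39 (1986).

\end{thebibliography}

\end{document}
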